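# Hessian measures and the Painlevé problem

Claude

*Autonomous unpublished manuscript*

## Abstract

We study which compact sets can carry the $k$-Hessian measure of a Lipschitz $k$-convex function in $\mathbf R^n$, for $2\le k\le n-1$. A nonflat Cantor set with $(n-k)$-dimensional densities $\theta_j$ is shown to be removable for Lipschitz solutions of the homogeneous $k$-Hessian equation exactly when $\sum\theta_j^{2/k}=\infty$. For $k\ge3$ we deduce that, in contrast with the Laplacian, removability is not a bi-Lipschitz invariant. We also prove a David–Semmes theorem in codimension $k$: an Ahlfors regular Hessian measure of a Lipschitz function is uniformly rectifiable. The proofs rest on a Carleson estimate for the $(k+1)$-Hessian of a $k$-convex function.

## 1. Introduction

Let $F_k[u]=S_k(\lambda(D^2u))$, where $S_k$ is the $k$th elementary symmetric function, and let $\Gamma_k=\{S_1>0,\dots,S_k>0\}$. Write $\Phi^k(\Omega)$ for the proper $k$-convex functions in $\Omega\subset\mathbf R^n$. Trudinger and Wang [15], [16] extended $F_k$ to a weakly continuous measure $\mu_k[u]$ on $\Phi^k(\Omega)$, using estimates for $\int|Du|^qF_l[u]$ with $l<k$. This paper concerns the borderline integral $\int|Du|^2F_k[u]$, which turns out to control the geometry of $\mu_k[u]$. Throughout,
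$$2\le k\le n-1,\qquad m=n-k .$$

Call a compact set $E$ *removable* if, for every open $\Omega\supset E$, each locally Lipschitz $u\in\Phi^k(\Omega)$ with $\mu_k[u]=0$ in $\Omega\setminus E$ has $\mu_k[u]=0$ in $\Omega$. The Painlevé problem asks for a description of these sets.

Sets with $\mathcal H^m(E)=0$ are removable by [16, Theorem 3.1]. In the other direction, He [5] and Liu, Ma and Zang [7], building on Labutin's estimates [6], recently bounded $|Du(x)|$ by a local average plus the potential
$$(1.1)\qquad \int_0^R\Big(\frac{\mu_k[u](B_r(x))}{r^m}\Big)^{1/k}\frac{dr}r .$$
So a set is not removable if it carries a nonzero measure for which this potential is bounded.

For the Laplacian, the range between these two conditions is governed by cancellation in the Riesz transform. The criterion for Cantor sets is due to Mateu, Tolsa and Verdera [9] and Mateu and Tolsa [8]. Uniform rectifiability was proved by Mattila, Melnikov and Verdera [10] and by Nazarov, Tolsa and Volberg [11]. Bi-Lipschitz invariance is due to Tolsa [13] and Dąbrowski and Tolsa [3]. We address these three questions for $F_k$, where there is no singular integral representation.

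Fix an integer $N$ with $\rho=N^{-1/m}\le1/100$, points $z_1,\dots,z_N\in B_{1/2}$ at mutual distances at least $40\rho$, and ratios $\rho_j\in[\rho,2\rho]$ with $\rho_j\to\rho$. Put $r_0=1$, $r_j=\rho_1\cdots\rho_j$ and $\mathcal G_0=\{B_1\}$. The family $\mathcal G_{j+1}$ is obtained by replacing each $B_{r_j}(x)\in\mathcal G_j$ with the $N$ balls $B_{r_{j+1}}(x+r_jz_a)$. The resulting *Cantor set* and its densities are
$$(1.2)\qquad E=\bigcap_j\bigcup_{B\in\mathcal G_j}\overline B,\qquad \theta_j=N^{-j}r_j^{-m}.$$
We call $E$ *nonflat* if the points $z_a$ do not lie in one hyperplane. When $\theta_j\to0$, the set has dimension $m$ and its $\mathcal H^m$ measure is not $\sigma$-finite.

**THEOREM 1.1.** *A nonflat Cantor set is removable if and only if $\sum_j\theta_j^{2/k}=\infty$.*

The potential (1.1) gives nonremovability only when $\sum\theta_j^{1/k}<\infty$. Thus cancellation doubles the exponent. Flat sets behave differently, and this has the following consequence.

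**THEOREM 1.2.** *Let $3\le k\le n-1$. There are a nonremovable compact set $E$ and a bi-Lipschitz homeomorphism $\Psi$ of $\mathbf R^n$ such that $\Psi(E)$ is removable. The bi-Lipschitz constant can be taken arbitrarily close to $1$.*

In particular, no bi-Lipschitz invariant condition, such as the one in [3], can characterize removability for $k\ge 3$.

Rectifiability nevertheless survives. A closed set $E$ is *Ahlfors regular* if $\mathcal H^m(E\cap B_r(x))\approx r^m$ for $x\in E$ and $0<r<\operatorname{diam}E$. It is *uniformly rectifiable* if, in addition, a fixed proportion of each such $E\cap B_r(x)$ lies in the image of an $m$-dimensional ball of radius $r$ under a map with fixed Lipschitz constant.

**THEOREM 1.3.** *Let $E$ be Ahlfors regular and $c_0>0$. Suppose that for each $x\in E$ and $0<r<\operatorname{diam}E$ there is $u\in\Phi^k(B_{2r}(x))$ with $|Du|\le1$ and*
$$\mu_k[u](E\cap B_r(x))\ge c_0r^m .$$
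*Then $E$ is uniformly rectifiable.*

The analogous linear statement, for Riesz transforms in higher codimension, appears in the recent preprint [12], which we do not use. We do not characterize all removable compact sets, and Theorem 1.2 is left open for $k=2$.

The paper is arranged as follows. Section 2 extends $F_{k+1}$ to continuous $k$-convex functions, as a distribution that measures the failure of convexity. Section 3 proves the Carleson estimate for this distribution (Theorem 3.2). Theorem 1.3 follows in Section 4. The two halves of Theorem 1.1 occupy Sections 5 and 6, and Theorem 1.2 is proved in Section 7.

## 2. The operator $F_{k+1}$ on $k$-convex functions

We shall use the following known results, in which $\Omega'\subset\subset\Omega$.

**(A)** A sequence in $\Phi^k(\Omega)$ that is bounded in $L^1_{\rm loc}$ has a subsequence converging in $L^1_{\rm loc}$ to some $u\in\Phi^k(\Omega)\subset W^{1,1}_{\rm loc}(\Omega)$. The Hessian measures of this subsequence converge weakly to $\mu_k[u]$ [16, Theorem 1.1].

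**(B)** For $u\in\Phi^k(\Omega)$ and $l\le k$, we have $\mu_l[u](\Omega')\le C\|u\|_{L^1(\Omega)}^l$ [16, Theorem 3.1].

**(C)** If $\Omega$ is bounded, $u,v\in\Phi^k(\Omega)\cap C^0(\overline\Omega)$, $\mu_k[u]\ge\mu_k[v]$ and $u\le v$ on $\partial\Omega$, then $u\le v$ [15]. In a ball, the Dirichlet problem with smooth boundary values and smooth nonnegative right-hand side has a continuous solution [14]. It depends continuously on the data in the uniform norm, and it is smooth if the right-hand side is positive [2]. For zero boundary values, $\|u\|_{L^1}\le C\mu_k[u](\Omega)^{1/k}$ [16, (6.3)].

**(D)** Let $u\in\Phi^k(\Omega)$. If $\mu_k[u]=0$, or if $u$ is smooth and $F_k[u]$ is constant, then $\|u\|_{C^{0,1}(\Omega')}\le C\|u\|_{L^1(\Omega)}$; see [16, Corollary 3.4] and [7, Theorem 1.1].

Functions with $\mu_k[u]=0$ are called *$k$-harmonic*. The matrices $F_l^{ij}=\partial F_l/\partial u_{ij}$ are divergence free and satisfy
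$$(2.1)\qquad F_{l+1}^{ij}=F_l\delta_{ij}-F_l^{ia}u_{aj},\qquad F_l^{ij}u_{ij}=lF_l,\qquad F_l^{ii}=(n-l+1)F_{l-1}.$$
For $k$-convex $u$ and $l\le k$ they are nonnegative. We start with a variant, for bounded functions, of the gradient estimates in [16, Section 4].

**LEMMA 2.1.** *If $w\in\Phi^k(\Omega)$ is smooth and $|w|\le2$, then for $l=0,\dots,k-1$,*
$$\int_{\Omega'}|Dw|^{k+1-l}F_l[w]\le C(n,\Omega,\Omega').$$

*Proof.* Let $\lambda\in\Gamma_k$ and $1\le j<k$, and write $S_{j;i}=S_j|_{\lambda_i=0}$. Newton's inequalities give
$$\lambda_i\ge-\frac{S_{k;i}}{S_{k-1;i}}\ge-\frac jk\,\frac{S_{j;i}}{S_{j-1;i}},$$
so that $kS_j\ge(k-j)S_{j;i}$. The last inequality is trivial for $j=k$.

Take $j=l+1$, $q=k-j$ and $X^i=|Dw|^qF_j^{ia}w_a$. With $e=Dw/|Dw|$, (2.1) gives
$$\operatorname{div}X=|Dw|^q\big(kF_j-qF_{j+1}^{ab}e_ae_b\big)\ge0 .$$
Let $\zeta$ be a cut-off function and $\eta=\zeta^{q+2}$. Testing with $\eta(w+2)$, we obtain
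$$\int\eta\,X\cdot Dw\le C\int\zeta^{q+1}|Dw|^{q+1}F_l .$$
On the other hand, (2.1) and an integration by parts give
$$\int\eta\,X\cdot Dw=\Big(1+\frac l{q+2}\Big)\int\eta|Dw|^{q+2}F_l+\frac1{q+2}\int|Dw|^{q+2}F_l^{ib}w_i\eta_b .$$
The last term is absent for $l=0$. For $l\ge1$ its modulus is at most $C\int_{\operatorname{supp}\zeta}|Dw|^{q+3}F_{l-1}$. Since $q+2=k+1-l$, the lemma follows from Young's inequality, (B) and induction on $l$. $\square$

**THEOREM 2.2.** *Let $u,v\in\Phi^k(B_2)$ be smooth, with $|u|,|v|\le2$. Then for $\varphi\in C_0^\infty(B_1)$,*
$$(2.2)\qquad\Big|\int\varphi\,(F_{k+1}[u]-F_{k+1}[v])\Big|\le C(n)\|\varphi\|_{C^3}\sup_{B_2}|u-v|^{1/2}.$$

*Proof.* Put $g=u-v$ and $w=v+tg$. By (2.1), the integral equals
$$\int_0^1\!\!\int gF_{k+1}^{ij}[w]\varphi_{ij}=\int_0^1\!\!\int\Big(gF_k[w]\Delta\varphi+F_k^{ia}[w]\,w_j\,(g_a\varphi_{ij}+g\varphi_{ija})\Big).$$
For a cut-off function $\zeta$ equal to $1$ on $B_1$, (B) gives
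$$\int_0^1\!\!\int\zeta F_k^{ij}g_ig_j=\frac12\int_0^1\!\!\int g^2F_k^{ij}\zeta_{ij}-\int\zeta g\,(F_k[u]-F_k[v])\le C\sup|g| .$$
Now apply the Cauchy–Schwarz inequality, (B), and Lemma 2.1 with $l=k-1$. $\square$

By mollification, $F_{k+1}[u]$ is therefore defined as a distribution for every continuous $u\in\Phi^k(\Omega)$, and (2.2) continues to hold. This distribution is unchanged when an affine function is added to $u$.

**LEMMA 2.3.** *For $\lambda\in\Gamma_k$ and $s=\max\{0,-\min_i\lambda_i\}$, there are constants $c,C>0$, depending only on $n$, such that*
$$S_{k+1}(\lambda)\le CS_k(\lambda)^{1+1/k}-c\,s^{k+1}.$$

*Proof.* The Newton–Maclaurin inequalities give $S_{k+1}\le CS_k^{1+1/k}$, so we may assume $\lambda_n=-s<0$. Write $S_l'=S_{l;n}$ and $r=S_k'/S_{k-1}'$. Then $S_k=S'_{k-1}(r-s)$, so $r>s$. The same inequalities give $S'_{k-1}\ge cr^{k-1}$ and
$$S_{k+1}=S'_{k+1}-sS_k'\le S_k'\Big(\frac k{k+1}r-s\Big).$$
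If $r\le(1+\frac1{2k})s$, the right side is at most $-cs^{k+1}$. Otherwise $S_k\ge cs^k$, and it suffices to enlarge $C$. $\square$

**LEMMA 2.4.** *Let $\Omega$ be convex, $v\in\Phi^k(\Omega)$, and let $S$ be closed with $\mathcal H^{n-1}(S)=0$. If $\mu_k[v]=0$ and $F_{k+1}[v]=0$ in $\Omega\setminus S$, then $v$ is convex. If also $\Omega=\mathbf R^n$ and $F_{k+1}[v]=0$ everywhere, then $\mu_k[v]$ is invariant under translations along some $m$-dimensional subspace.*

*Proof.* In a closed ball contained in $\Omega\setminus S$, (C) and (D) show that $v$ is the uniform limit of smooth solutions of $F_k[v_\varepsilon]=\varepsilon$. By (2.2) and Lemma 2.3, the negative part of $D^2v_\varepsilon$ tends to zero in $L^{k+1}_{\rm loc}$. Hence $v$ is locally convex off $S$. Almost every line in a given direction misses $S$, so $D^2v\ge0$ in $\Omega$ as a distribution.

For the second assertion, let $j$ be the dimension of the domain of the Legendre transform of $v$. Subtract a linear function whose gradient lies in the relative interior of this domain. After a rotation, $v=h(x_1,\dots,x_j)$, where $h\to\infty$ at infinity. If $j>k$, then $\mu_{k+1}[h]=0$, and comparison with constants gives a contradiction. Thus $j\le k$. $\square$

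## 3. Energy estimates

Let $q(x)=2|x|^2$ and $\mathbf T=\mathbf R^n/8\mathbf Z^n$. Let $\mathcal P$ consist of the smooth functions $w$ with $\lambda(D^2w)\in\Gamma_k$ for which $w-q$ is $8\mathbf Z^n$-periodic. On $\mathcal P$ the integrals $\int_{\mathbf T}F_l[w]$ are constant. Define
$$I(w)=\int_{\mathbf T}|D(w-q)|^2F_k[w]\ge0 .$$
Consider a smooth path in $\mathcal P$ and put $\phi=w-q$. Integrating by parts and using $F_k^{ij}w_{ija}=D_aF_k$, we find
$$(3.1)\qquad\frac d{dt}I(w)=2\int_{\mathbf T}\dot w\,G,\qquad G=F_k^{ij}\phi_{ia}\phi_{ja}-F_k\Delta\phi .$$
By (2.1),
$$(3.2)\qquad G=-(k+1)F_{k+1}+4(n-2k)F_k+16(n-k+1)F_{k-1}.$$

A variation $v-t\varphi$ need not be $k$-convex. The next lemma replaces it with an admissible variation that lowers $I$ at essentially the same rate or faster. We use Berman's approximation of envelopes by an exponential penalty [1].

**LEMMA 3.1.** *For $v\in\mathcal P$ and $\varphi\in C^\infty(\mathbf T)$ there is a smooth path $w_t\in\mathcal P$, $0\le t\le1$, with $w_0=v$, $|w_t-v|\le\sup|\varphi|$ and*
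$$(3.3)\qquad I(w_1)\le I(v)+2(k+1)\int_0^1\!\!\int_{\mathbf T}\varphi F_{k+1}[w_t]+C(n)\sup|\varphi| .$$

*Proof.* Assume $\varphi\not\equiv0$. For $0<\varepsilon\le1$ consider
$$(3.4)\qquad\log F_k[w]=\log F_k[v]+\frac{w-v+t\varphi}\varepsilon ,$$
which is solved by $v$ at $t=0$. In this proof $C'$ may depend on $v$ and $\varphi$, but not on $\varepsilon$ or $t$.

The maximum principle gives $|w-v|\le\sup|\varphi|$. Differentiate (3.4) twice in a direction $e$. At a maximum of $w_{ee}$, the concavity of $\log F_k$ gives $w_{ee}\le C'$. As $\Delta w>0$, it follows that $|D^2w|\le C'$. For fixed $\varepsilon$ the equation is thus uniformly elliptic. Its linearization $L-1/\varepsilon$, where $L=F_k^{-1}F_k^{ij}D_{ij}$, is invertible. The Evans–Krylov theorem and the continuity method therefore yield a smooth path $w_t$.

Put $f=-\dot w$. Differentiation of (3.4) in $t$ gives
$$\varepsilon Lf=f-\varphi,\qquad \varepsilon L\ddot w\ge\ddot w .$$
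Hence $\ddot w\le0$, so $f$ increases with $t$. At $t=0$ the maximum principle gives $|f-\varphi|\le C'\varepsilon$. Thus $g=f-\varphi+C'\varepsilon$ is nonnegative for all $t$. Moreover
$$\int(f-\varphi)F_k=\varepsilon\int F_k^{ij}f_{ij}=0,$$
so $\int gF_k\le C'\varepsilon$.

By (3.2), Lemma 2.3 and the Hessian bound, $G\ge-C'F_k$ and $|G|\le C'$. Consequently
$$\int fG\ge\int\varphi G-C'\varepsilon .$$
Insert this in (3.1), use (3.2), and take $\varepsilon$ small. $\square$

For a ball $B=B_r(y)$, let $u_B(x)=u(y+rx)/r$ and
$$\delta(u;B)=\sup\big\{|\langle F_{k+1}[u_B],\varphi\rangle|:\ \varphi\in C_0^\infty(B_1),\ \|\varphi\|_{C^3}\le1\big\}.$$

**THEOREM 3.2.** *Let $u\in\Phi^k(\Omega)$ with $|Du|\le1$, let $\Omega'\subset\subset\Omega$ and $\varepsilon>0$, and let $0<a_j\le1$ satisfy $a_{j+1}\le a_j/2$. For each $j\ge1$ let $\mathcal B_j$ be a finite family of disjoint balls whose doubles lie in $\Omega'$. Suppose that for each $B\in\mathcal B_j$, of radius $r_B$, there are an affine function $\ell_B$ and a number $\omega_B\ge a_j/r_B$ such that*
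$$|u-\ell_B|\le\omega_Br_B\ \text{ in }2B,\qquad\delta(u;B)\ge\varepsilon\,\omega_B^{k+1}.$$
*Then*
$$(3.5)\qquad\sum_j\sum_{B\in\mathcal B_j}a_j\,\omega_B^{k+1}r_B^{m-1}\le C(n,\varepsilon,\Omega,\Omega').$$

*Proof.* By (2.2), $\delta(u;B)\le C$. Balls with radius above a fixed threshold therefore contribute at most $C\sum a_j$. After a finite covering and a dilation, we may assume that $\Omega=B_3$, that $u(0)=0$, and that all the doubled balls lie in $B_1$. We may also restrict to $j\le J$.

The function $\max\{u,q-4\}$ equals $u$ in $B_1$ and equals $q-4$ for $2\le|x|<3$. It thus extends to a $k$-convex function that differs from $q$ by a periodic function with bounded gradient. Mollifying, and then taking a convex combination with $q$, we obtain $v\in\mathcal P$ with
$$I(v)\le C(n),\qquad|v-u|\le\kappa a_J\ \text{ in }B_1 .$$
Here $\kappa\in(0,1/3)$ will be chosen below.

For each $B=B_r(y)$ choose a test function $\varphi_B$, as in the definition of $\delta$, with $\langle F_{k+1}[u_B],\varphi_B\rangle\le-\frac\varepsilon2\omega_B^{k+1}$. Put
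$$\varphi_j(x)=\kappa a_j\sum_{B\in\mathcal B_j}\varphi_B\Big(\frac{x-y}r\Big),$$
extended periodically. Starting from $v$, apply Lemma 3.1 successively with $\varphi_J,\varphi_{J-1},\dots,\varphi_1$.

Because the smallest perturbations come first, every function $w$ that occurs at stage $j$ satisfies
$$|w-u|\le3\kappa a_j\le3\kappa\,\omega_Br_B\quad\text{in }2B,\qquad B\in\mathcal B_j .$$
Apply (2.2) to $(w-\ell_B)_B/\omega_B$ and $(u-\ell_B)_B/\omega_B$. For small $\kappa=\kappa(n,\varepsilon)$ this gives
$$\int\varphi_jF_{k+1}[w]\le-\frac{\kappa\varepsilon}4\,a_j\sum_{B\in\mathcal B_j}\omega_B^{k+1}r_B^{m-1}.$$
Adding the inequalities (3.3) and using $I\ge0$, we obtain (3.5). $\square$

## 4. Uniform rectifiability

We need two results of David and Semmes about an Ahlfors regular set $E$ and its dyadic cubes. A family of cubes is *Carleson* if its members inside any cube $Q_0$ have total measure at most $C\mathcal H^m(Q_0)$.

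(i) A family is Carleson if a fixed proportion of the points of each $Q_0$ lie in boundedly many of its members contained in $Q_0$ [4, Lemma IV.1.12].

(ii) Call $(x,r)$ *$\varepsilon$-good* if there is a union $U$ of $m$-planes such that $E\cap B_r(x)$ lies within $\varepsilon r$ of $U$, and $U\cap B_r(x)$ lies within $\varepsilon r$ of $E$. Suppose that for every $\varepsilon$ the restriction of $d\mathcal H^m(x)\,dr/r$ to the remaining pairs is a Carleson measure. Then $E$ is uniformly rectifiable [4, Proposition II.3.18].

Criterion (ii) is also the one used in [11].

*Proof of Theorem 1.3.* Fix $\varepsilon\in(0,1)$. Call $(y,s)$ *flat* if there is an $m$-plane through $y$ whose intersection with $B_{3s}(y)$ lies within $\varepsilon s$ of $E$. Constants below depend only on $n$, $\varepsilon$, $c_0$ and the regularity constant.

Take a ball of dyadic radius centred on $E$ and rescale it to $B_1$. Let $u$ be the function given by the hypothesis, and put $\mu=\mu_k[u]$. By (B), $\mu(B_s(y))\le Cs^m$ whenever $B_{2s}(y)\subset B_2$. Define
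$$E_0=\{y\in E\cap B_1:\ \mu(B_s(y))\ge c_1s^m\text{ for all }s\le1/4\}.$$
The Vitali covering lemma gives $\mu(E\cap B_1\setminus E_0)\le Cc_1$. For small $c_1$ we therefore have $\mu(E_0)\ge c_0/2$, and hence $\mathcal H^m(E_0)\ge c>0$.

We claim that, for sufficiently large $R$, a pair $(y,s)$ with $y\in E_0$ and $s\le1/(8R)$ is flat provided that
$$(4.1)\qquad\delta(u;B_{Rs}(y))\le R^{-n-1},\qquad\mu\big(B_{Rs}(y)\cap\{\operatorname{dist}(\cdot,E)\ge s/R\}\big)\le s^m/R .$$
Otherwise take counterexamples with $R\to\infty$, and rescale each $B_s(y)$ to $B_1$. Along a subsequence the functions, less constants, converge locally uniformly to some $v\in\Phi^k(\mathbf R^n)$. The sets converge locally to an Ahlfors regular set $S$, and $\mathcal H^{n-1}(S)=0$ because $m\le n-2$.

By (A), the support of $\mu_k[v]$ lies in $S$ and contains $0$. The change of scale from $Rs$ to $s$ multiplies the first bound in (4.1) by at most $R^{m+2}\le R^n$. Hence $F_{k+1}[v]=0$, by (2.2). Lemma 2.4 now shows that $S$ contains an $m$-plane through $0$. This contradiction proves the claim.

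We next count the scales $s=2^{-j}\le1/(8R)$ at which (4.1) fails. Among the points where the first condition fails, choose a maximal family of disjoint balls $B_{Rs}(y)$. Theorem 3.2, with $a_j=R2^{-j}$ and $\omega_B=2$, shows that the $\mathcal H^m$ measures of these sets of points have bounded sum. For the second condition, Fubini's theorem gives
$$\sum_s\int_{E_0}s^{-m}\mu\big(B_{Rs}(y)\cap\{\operatorname{dist}(\cdot,E)\ge s/R\}\big)\,d\mathcal H^m(y)\le C\mu(B_{3/2}).$$
It follows from Chebyshev's inequality that at least half of $E_0$ consists of points with at most $C$ nonflat dyadic scales below $1$.

Fix a large power of two $\Lambda=\Lambda(\varepsilon)$. Call a cube of side length $l$ *bad* if $(y,\Lambda l)$ is nonflat for all its points $y$. By (i), the bad cubes form a Carleson family.

Given $(x,r)$, choose a dyadic $s\in[r,2r)$. Suppose that no cube of side length $s/\Lambda$ meeting $B_r(x)$ is bad. Choose in each of these cubes a point that is flat at scale $s$, and let $U$ be the union of the corresponding planes. Then $U$ shows that $(x,r)$ is $2\varepsilon$-good. The Carleson condition in (ii) follows, and the theorem is proved. $\square$

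## 5. Removable Cantor sets

Let $E$ be a nonflat Cantor set. The balls $10B$, $B\in\mathcal G_j$, are disjoint, and $10B'\subset\frac34B$ for each child $B'$ of $B$. The sequence $\theta_j$ is nonincreasing, and $\theta_{j+1}/\theta_j\to1$.

Let $K$ be the self-similar set obtained by taking $\rho_j\equiv\rho$. Denote its generations by $\mathcal K_j$ and its natural probability measure by $\sigma_K$. Then $\mathcal H^{n-1}(K)=0$, and $K$ lies in no hyperplane. As $j\to\infty$, the rescaled sets $E\cap B$, $B\in\mathcal G_j$, converge to $K$.

For a ball $B$ of radius $r$ put
$$\omega(u;B)=\inf_{\ell\text{ affine}}r^{-n-1}\int_{4B}|u-\ell| .$$
If $B'$ lies $M$ generations below $B$, then
$$(5.1)\qquad\omega(u;B')\le C_M\,\omega(u;B).$$

**LEMMA 5.1.** *As $M\to\infty$, we have $N^{-M}\sum_{B\in\mathcal K_M}\omega(v;B)^{k+1}\to0$, uniformly over convex $v$ with $\int_{B_4}|v|\le1$.*

*Proof.* We first show that $v$ is differentiable $\sigma_K$-almost everywhere. Suppose not, and fix $\eta>0$. There are then rational vectors $p\ne p'$ and a closed set $A\subset K$ of positive measure with the following property: at each $x\in A$, the subdifferential $\partial v(x)$ meets the closed balls of radius $\eta|p-p'|$ about both $p$ and $p'$.

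Let $e=(p-p')/|p-p'|$. Monotonicity of $\partial v$ gives
$$|e\cdot(x-y)|\le2\eta|x-y|\qquad(x,y\in A).$$
On rescaling at a density point of $A$, we obtain the same inequality on all of $K$. For small $\eta$ this is impossible, since $K$ lies in no hyperplane.

Now consider the quantities
$$N^{-M}\sum_{B\in\mathcal K_M}\big(\operatorname{diam}\partial v(\overline{4B})\big)^{k+1},\qquad M\ge1.$$
They decrease to zero, and they are upper semicontinuous on our compact family of functions $v$. By Dini's theorem they converge uniformly. Up to a constant they dominate the sums in the lemma. $\square$

Call $B\in\mathcal G_j$ *$\varepsilon$-bad* for $u$ if there is a ball $B^*$ of radius at least $\varepsilon r_j$ with
$$3B^*\subset4B\setminus E,\qquad\delta(u;B^*)>\varepsilon\,\omega(u;B)^{k+1}.$$

**LEMMA 5.2.** *There are $M$, $j_0$ and $\varepsilon>0$ with the following property. Let $j\ge j_0$ and $B\in\mathcal G_j$, and let $u\in\Phi^k(4B)$ be $k$-harmonic off $E$. If $B$ is not $\varepsilon$-bad, then its descendants $B'\in\mathcal G_{j+M}$ satisfy*
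$$N^{-M}\sum_{B'}\omega(u;B')^{k+1}\le\tfrac14\,\omega(u;B)^{k+1}.$$

*Proof.* Choose $M$ so that the sum in Lemma 5.1 is at most $1/8$. Suppose there are counterexamples with $j\to\infty$ and $\varepsilon\to0$. Rescale, subtract affine functions and normalize, so that $B=B_1$ and $\int_{B_4}|u|=\omega(u;B)=1$.

By (A) and (D), a subsequence converges in $L^1_{\rm loc}(B_4)$, and locally uniformly off $K$, to some $v\in\Phi^k(B_4)$. Off $K$ we have $\mu_k[v]=0$, and also $F_{k+1}[v]=0$ by (2.2). Lemma 2.4 shows that $v$ is convex. The numbers $\omega(u;B')$ converge to the corresponding numbers for $v$ and $\mathcal K_M$, which contradicts the choice of $M$. $\square$

**LEMMA 5.3.** *Let $u$ be Lipschitz and $k$-convex near $E$, and $k$-harmonic off $E$. Put $T_j=N^{-j}\sum_{B\in\mathcal G_j}\omega(u;B)^{k+1}$. For any nonincreasing sequence $t_j\in(0,1]$ there are $b_j\ge0$ such that, for large $j$,*
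$$(5.2)\qquad T_{j+M}\le\tfrac14T_j+Ct_j^{k+1}+b_j,\qquad\sum_j\frac{t_jb_j}{\theta_j}<\infty .$$
*The constant $C$ does not depend on the sequence $t_j$.*

*Proof.* Use Lemma 5.2 on the balls that are not bad, and (5.1) on the rest. This gives the first inequality, with
$$b_j=CN^{-j}\sum\omega(u;B)^{k+1},$$
where the sum is over the bad balls of $\mathcal G_j$ with $\omega(u;B)\ge t_j$.

By (D), the associated balls $B^*$ satisfy the hypotheses of Theorem 3.2, with $a_j=t_jr_j$, $\omega_{B^*}=C(\varepsilon)\omega(u;B)$ and a smaller value of $\varepsilon$. Here we first divide $u$ and $a_j$ by the Lipschitz constant, if it exceeds $1$. Since $r_j^m=N^{-j}/\theta_j$, estimate (3.5) gives the second inequality. $\square$

*Proof of Theorem 1.1, first half.* Suppose that $E$ is not removable. Take $u$ as in Lemma 5.3 with $\mu_k[u](E)>0$. By (B),
$$\mu_k[u](B)\le C\omega(u;B)^kr_j^m\qquad(B\in\mathcal G_j).$$
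Summing over $B$ and using Hölder's inequality, we get
$$(5.3)\qquad T_j\ge c\,\theta_j^{1+1/k}.$$

Take $t_j=\eta\theta_j^{1/k}$, with $\eta$ so small that $Ct_j^{k+1}\le T_j/4$. The numbers $Y_j=\theta_j^{1/k-1}T_j$ then satisfy
$$Y_{j+M}\le\tfrac34Y_j+2\theta_j^{1/k-1}b_j$$
for large $j$. By (5.2), $\sum Y_j<\infty$. By (5.3), $\sum\theta_j^{2/k}<\infty$. $\square$

## 6. Construction of Lipschitz solutions

For the converse we show that the means of $Du$ with respect to $\mu_k[u]$ form a martingale with controlled increments. We then choose the measure by a fixed point argument. The first step is a decay estimate.

**LEMMA 6.1.** *There are $M$, $j_0$ and $C$ such that, for $j\ge j_0$, $B\in\mathcal G_j$ and $u\in\Phi^k(4B)\cap L^1(4B)$, the descendants $B'\in\mathcal G_{j+M}$ satisfy*
$$(6.1)\qquad N^{-M}\sum_{B'}\omega(u;B')^2\le\tfrac18\,\omega(u;B)^2+C\Big(\frac{\mu_k[u](4B)}{r_j^m}\Big)^{2/k}.$$

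*Proof.* Let $v$ be $k$-harmonic in $B_4$, with $\int_{B_4}|v|\le1$. Apply Lemma 5.3 to $v$ and the set $K$, for which $\theta_j=1$, taking $t_j$ constant and arbitrarily small. We find that $T_j(v)\to0$.

By (D), these functions $v$ form a compact family, and $T_i(v)\le CT_j(v)$ for $i\ge j$. Since each $T_j$, $j\ge1$, is continuous on the family, the convergence is uniform. Choose $M$ so that
$$N^{-M}\sum_{B'\in\mathcal K_M}\omega(v;B')^2\le\tfrac1{16}$$
for all such $v$.

A compactness argument using (A) now yields $\eta>0$ and $j_0$ such that (6.1) holds without its last term whenever $j\ge j_0$ and $\mu_k[u](4B)\le\eta\,\omega(u;B)^kr_j^m$. In the remaining case (6.1) follows from (5.1). $\square$

Fix $J$. For each $B\in\mathcal G_J$ choose a nonnegative $\psi_B\in C_0^\infty(\frac12B)$ with integral $N^{-J}$. Given $g\in[0,1]^{\mathcal G_J}$, let $u=u^g$ solve
$$(6.2)\qquad\mu_k[u]=\mu:=\sum_Bg_B\psi_B\,dx\quad\text{in }B_{10},\qquad u=0\quad\text{on }\partial B_{10}.$$
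When all $g_B$ are positive, define for $B\in\mathcal G_j$, $j\le J$,
$$p_B=\frac1{\mu(B)}\int_BDu\,d\mu .$$
The following lemma replaces the antisymmetry of the Riesz kernel.

**LEMMA 6.2.** *For every affine function $\ell$,*
$$(6.3)\qquad|p_B-D\ell|\le C(n)\,r_j^{-n-1}\int_{4B}|u-\ell| .$$

*Proof.* Subtract $\ell$ and normalize, so that $B=B_1$ and $\int_{B_4}|u|=1$. Adding a small positive constant to the density in (6.2) gives smooth solutions $w$ that converge uniformly to $u$. It is enough to prove that
$$(6.4)\qquad\Big|\int_{B_2}Dw\,F_k[w]\Big|\le C\int_{B_2}F_k[w].$$

By (D), $|w|+|Dw|\le C$ in $\overline B_3\setminus B_1$, and so $w\le C$ in $B_3$. For large $\Lambda=\Lambda(n)$, the $\Lambda$-Lipschitz function
$$\tilde w(x)=\max_{|y|\le3}\big(w(y)-\Lambda|x-y|\big)$$
therefore agrees with $w$ for $3/2\le|x|\le5/2$. For $|x|\le2$ the maximum is attained in $\overline B_2$. Thus $\tilde w$ is $k$-convex in $B_{5/2}$, being locally a supremum of translates of $w$.

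Both integrals in (6.4) are unchanged by variations with compact support in $B_2$. Indeed, the first variation of the integral on the left, in the direction $f$, is
$$\int\big(f_aF_k+w_aF_k^{ij}f_{ij}\big)=\int f\,\big(F_k^{ij}w_{ija}-D_aF_k\big)=0 .$$
The integrals thus take the same values on the mollifications of $w$ and of $\tilde w$. For the latter, (6.4) is immediate with $C=\Lambda$. Letting the mollification parameter tend to zero completes the proof. $\square$

For a ball $B$ of radius $r$ put
$$s(u;B)=\inf_{c\in\mathbf R}r^{-n-1}\int_{4B}|u-c| .$$

**THEOREM 6.3.** *If $\sum\theta_j^{2/k}<\infty$, there is a constant $C_1$, independent of $J$ and $g$, such that*
$$(6.5)\qquad N^{-J}\sum_{B\in\mathcal G_J}s(u^g;B)\le C_1 .$$

*Proof.* By continuity we may assume that all $g_B>0$. Choose a ball of $\mathcal G_J$ uniformly at random, and let $B^j$ be its ancestor in $\mathcal G_j$. Write $\mathbb E_j$ for conditional expectation given $B^j$, and put
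$$\omega_j=\omega(u;B^j),\qquad p_j=p_{B^j},\qquad g_j=N^j\mu(B^j)\in(0,1].$$
Both $g_j$ and $g_jp_j$ are martingales. By (6.3),
$$(6.6)\qquad|p_{j+1}-p_j|\le C\omega_j,\qquad s(u;B^J)\le C(|p_J|+\omega_J),\qquad|p_0|\le C .$$

With $M$ as in Lemma 6.1, introduce the weights
$$Z_j=\sum_{i\le j}2^{-(j-i)/M}g_i^{1/k}.$$
They satisfy $g_j^{2/k}\le Z_j\le C$ and $Z_{j+M}\ge Z_j/2$. Since $\mu(4B^j)=g_j\theta_jr_j^m$, estimate (6.1) gives
$$\mathbb E\frac{\omega_{j+M}^2}{Z_{j+M}}\le\frac14\,\mathbb E\frac{\omega_j^2}{Z_j}+C\theta_j^{2/k}\qquad(j_0\le j\le J-M).$$
For $j<j_0+M$ we have $\omega_j\le Cg_0^{1/k}$ by (C), so that $\omega_j^2/Z_j\le C$. Hence
$$(6.7)\qquad\sum_j\mathbb E\,\omega_j^2\le C\sum_j\mathbb E\,\frac{\omega_j^2}{Z_j}\le C .$$

Next let $A_j=g_{j+1}/g_j-1$, so that $|A_j|\le N$. We claim that
$$(6.8)\qquad\sum_j\mathbb E\,Z_jA_j^2\le C .$$
The function $h(t)=1+(t-1)/k-t^{1/k}$ is nonnegative for $t\ge0$, and $h(t)\ge c(t-1)^2$ on $[0,N]$. With $e_j=\mathbb Eg_j^{1/k}\in[0,1]$, the martingale property gives
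$$\mathbb E\,g_i^{1/k}h(g_j/g_i)=e_i-e_j\qquad(i\le j).$$
Separating the cases $g_j\ge g_i/2$ and $g_j<g_i/2$, we obtain
$$\mathbb E\,g_i^{1/k}A_j^2\le C(e_j-e_{j+1})+C(e_i-e_j).$$
For fixed $d=j-i$, the sum of the right side over $j$ is at most $C(d+1)$. Multiplying by $2^{-d/M}$ and summing over $d$ proves (6.8).

Finally let $d_j=p_{j+1}-p_j$. Since $\mathbb E_j(g_{j+1}d_j)=0$, we have $\mathbb E_jd_j=-\mathbb E_j(A_jd_j)$. By (6.6)–(6.8) and the Cauchy–Schwarz inequality,
$$\sum_j\mathbb E\,|\mathbb E_jd_j|\le C\sum_j\mathbb E\,|A_j|\omega_j\le C .$$
The differences $d_j-\mathbb E_jd_j$ are orthogonal, so by (6.7) their sum is bounded in $L^2$. Thus $\mathbb E|p_J|\le C$, and (6.5) follows from (6.6) and (6.7). $\square$

*Proof of Theorem 1.1, second half.* Assume that $\sum\theta_j^{2/k}<\infty$. Let $\chi:[0,\infty)\to[0,1]$ be continuous, equal to $1$ on $[0,2C_1]$ and to $0$ on $[4C_1,\infty)$. By (C) and Brouwer's theorem there is $g$ such that
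$$g_B=\chi\big(s(u^g;B)\big)\qquad\text{for all }B\in\mathcal G_J .$$
Write $u_J=u^g$. By (6.5), at least half of the $g_B$ equal $1$. So $\mu_k[u_J]$ has mass at least $1/2$.

If $g_B>0$, then $s(u_J;B)\le4C_1$, and (D) gives $|Du_J|\le C$ in $2B\setminus B$. By (C) and (D), the same bound holds near $\partial B_5$. The function $u_J$ is $k$-harmonic near the closure of
$$D=B_5\setminus\bigcup_{g_B>0}\tfrac32\overline B .$$
For small vectors $\xi$ we have $u_J(x+\xi)\le u_J(x)+C|\xi|$ on $\partial D$, and hence in $D$ by (C). Thus $|Du_J|\le C$ in $D$, with $C$ independent of $J$.

By (A), a subsequence converges to some $u\in\Phi^k(B_5)$ whose Hessian measure is supported in $E$ and has mass at least $1/2$. We have $|Du|\le C$ off the null set $E$, and $u\in W^{1,1}_{\rm loc}$. So $u$ is Lipschitz, and $E$ is not removable. $\square$

## 7. Application to bi-Lipschitz maps

Write the points of $\mathbf R^n$ as $X=(x,y)\in\mathbf R^{m+1}\times\mathbf R^{k-1}$. For subsets of the first factor there is a different way to produce Lipschitz solutions.

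**THEOREM 7.1.** *Let $E\subset\mathbf R^{m+1}\times\{0\}$ be compact. If $E$ carries a probability measure $\sigma$ for which $\int|x-z|^{-m}d\sigma(z)$ is bounded, then $E$ is not removable.*

*Proof.* The function
$$U(x,s)=\int(|x-z|^2+s^2)^{-m/2}\,d\sigma(z)$$
is bounded and harmonic in $\mathbf R^{m+1}\times(0,\infty)$. Its derivative $-U_s$ is a multiple of the Poisson integral of $\sigma$, so it tends weakly to $c\sigma$ as $s\to0$, with $c>0$. Let $v$ be the Newtonian potential in $\mathbf R^{m+1}$ (logarithmic if $m=1$) with $\Delta v=c\sigma$. Put
$$V(x,s)=v(x)+\int_0^sU(x,t)\,dt .$$
Then $\Delta_xV=-U_s=-V_{ss}$, so $V$ is harmonic for $s>0$. Also
$$|DV|\le C\int|x-z|^{-m}d\sigma(z)\le C .$$

The minimum of $V$ is attained precisely on a compact set $Z\subset\{s=0\}$. Choose $R$ with $E\cup Z\subset B_{R/2}$, and define
$$W(X)=V(x,|y|)+(|X|-R)^+,\qquad u=\sup\{w\in\Phi^k(\mathbf R^n):w\le W\}.$$
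Translating the competitors shows that $u$ is Lipschitz. It is therefore also $k$-convex.

We claim that $u$ is $k$-harmonic in $B_R\setminus E$. By the viscosity characterization in [16, Section 2], it suffices to exclude a smooth $\phi$ with $\lambda(D^2\phi)\in\Gamma_k$ touching $u$ from below at a point $X$ of this set. At such a point $u(X)=W(X)$, since otherwise $u$ could be increased near $X$. Thus $\phi$ touches $W$ from below.

Let $P$ be the span of $\mathbf R^{m+1}$ and $X$. The restriction of $W$ to $P$ is harmonic near $X$, whether $y=0$ or $y\ne0$. However, a matrix with eigenvalues in $\Gamma_k$ has positive trace on every subspace of dimension at least $n-k+1=m+1$. This contradiction proves the claim.

For small $\eta>0$, the convex function $\min W+\eta(|X|-R/2)^+$ lies below $W$. Hence $u>\min W$ on $\partial B_R$, whereas $u=\min W$ on $Z$. By (C), $u$ is not $k$-harmonic in $B_R$. $\square$

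*Proof of Theorem 1.2.* For large $N$ we can choose the points $z_a$ in $\mathbf R^{m+1}$, at mutual distances at least $50\rho$. This is possible because $N=\rho^{-m}$ is much smaller than $\rho^{-m-1}$. Choose the ratios $\rho_j$ so that
$$\theta_j=(1+j/2)^{-3/2}.$$
The natural measure $\sigma$ on the resulting set $E$ satisfies
$$\int|x-z|^{-m}d\sigma(z)\le C\sum_j\theta_j<\infty .$$
By Theorem 7.1, $E$ is not removable.

Given $\eta\in(0,1/2)$, choose points $z_a'\in B_{1/2}$, not contained in a hyperplane, with $|z_a'-z_a|\le\eta\rho$. Let $E'$ be the Cantor set formed from these points with the same ratios. For $k\ge3$ we have $\sum\theta_j^{2/k}=\infty$, so $E'$ is removable by Theorem 1.1.

Let $\zeta(X)=\min\{1,(2-|X|)^+\}$. For a ball $B\in\mathcal G_{j+1}$ in the construction of $E$, let $X_B$ be its centre and $a(B)$ its index among the children of its parent. Define
$$\Psi(X)=X+\sum_{j\ge0}\ \sum_{B\in\mathcal G_{j+1}}r_j\,\big(z'_{a(B)}-z_{a(B)}\big)\,\zeta\Big(\frac{X-X_B}{r_{j+1}}\Big).$$
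The series converges uniformly. The gradients of its terms are bounded by $\eta$ and are supported in the disjoint annuli $\overline{2B}\setminus B$. Hence $\Psi-\mathrm{id}$ is $\eta$-Lipschitz, and $\Psi$ is a bi-Lipschitz homeomorphism of $\mathbf R^n$. It sends $\sum_jr_jz_{a_j}$ to $\sum_jr_jz'_{a_j}$, so $\Psi(E)=E'$. $\square$
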